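\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Blowup for the logarithmic Keller--Segel system]{Blowup solutions for the Keller--Segel system with logarithmic sensitivity above the Fujie--Senba exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fully parabolic Keller--Segel system with sensitivity $\chi\log v$ in a bounded domain of $\R^N$, $N\ge3$. Fujie and Senba obtained bounded solutions for $\chi<\frac N{N-2}$ when the cells diffuse much faster than the signal, and conjectured that this exponent is critical. In the same regime, we construct finite time blowup solutions for \emph{every} $\chi>\frac N{N-2}$ and describe their profile. The ratio $u/v^\chi$ acts as a nonlocal coefficient in a semilinear heat equation. It tends to zero at the singularity, at a rate fixed by a self-consistency condition, and this gives an \emph{anomalous} blowup speed. For an arbitrary ratio of the diffusivities, we obtain blowup for all $\chi$ between the Sobolev and the Joseph--Lundgren exponents. In dimension three, the two ranges are $\chi>3$ and $\chi>5$.
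\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the chemotaxis system
\begin{equation}\label{KS}
\left\{\begin{array}{rcll}
\partial_tu&=&\Delta u-\chi\nabla\cdot\Big(\dfrac uv\nabla v\Big)&\text{in }\Omega\times(0,T),\\[2mm]
\tau\partial_tv&=&\Delta v-v+u&\text{in }\Omega\times(0,T),\\
\partial_\nu u&=&\partial_\nu v=0&\text{on }\partial\Omega\times(0,T),\\
(u,v)(0)&=&(u_0,v_0)&\text{in }\Omega,
\end{array}\right.
\end{equation}
where $\Omega\subset\R^N$ is smooth and bounded, $N\ge3$, and $\chi,\tau>0$. Here $u$ is a cell density, $v$ is a chemical signal, and $\tau$ is the ratio of their diffusivities. The logarithmic sensitivity expresses the Weber--Fechner law and goes back to \cite{KS}. It weakens the attraction where the signal is large, and the basic question is how large $\chi$ must be for a singularity to form nevertheless.

Let us recall what is known. For $\tau=1$ and $\chi<\sqrt{2/N}$, all solutions are global and bounded \cite{W11,F}. Global generalized solutions exist for $\chi<\sqrt8$ if $N=3$ and for $\chi<\frac N{N-2}$ if $N\ge4$ \cite{LW}. Fujie and Senba \cite{FS} considered convex domains and $\chi<\frac N{N-2}$, and proved that the solution with given data is global and bounded when $\tau$ is large. (They put the small constant $1/\tau$ in front of $\partial_tu$, which is the same system in another unit of time.) They conjectured that the critical value is
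\[
\chi=\frac N{N-2},
\]
with blowup solutions above it; see \cite{LC,Le} for recent accounts. The only published finite time blowup result that we know of is due to Nagai and Senba \cite{NS}. It requires $\tau=0$ and $\chi>\frac{2N}{N-2}$. For $\tau>0$, arbitrarily large growth is exhibited in \cite{W22}. The energy argument which gives blowup for the linear sensitivity \cite{W13} has no known counterpart for \eqref{KS}.

As observed in \cite{FS}, the formal limit of \eqref{KS} as $\tau\to\infty$ is the nonlocal equation
\begin{equation}\label{shadow}
\partial_tv=\Delta v-v+\theta(t)v^\chi,\qquad \theta(t)=\frac{\int_\Omega u_0}{\int_\Omega v^\chi}.
\end{equation}
This is an instance of the shadow Gierer--Meinhardt equation. Duong, Kavallaris and Zaag \cite{DKZ} constructed blowup solutions of that equation with $\theta(t)\to\theta^*>0$, following the method of \cite{BK,MZ}. Duong, Ghoul, Kavallaris and Zaag \cite{DGKZ} then found a regime in which $\theta(t)\to0$. Their idea is to absorb $\theta$ in the amplitude, to treat its logarithmic derivative as an unknown which deforms the flat profile of \cite{BK,MZ}, and to recompute this unknown by integrating over the deformed profile.

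We apply this idea to \eqref{KS} with $\tau<\infty$. Cells then leak out of the singular region, so that $\theta\to0$ for all $\chi>\frac N{N-2}$. Throughout the paper,
\begin{equation}\label{const}
n=\frac N2,\qquad\alpha=\frac1{\chi-1},\qquad k=\alpha+1=\chi\alpha,\qquad m=n-k .
\end{equation}
Thus $\chi>\frac N{N-2}$ means that $\chi>1$ and $m>0$. Our main result reads as follows.

\begin{theorem}\label{th1}
Let $N\ge3$ and $\chi>\frac N{N-2}$. There is $\tau_0(N,\chi)$ such that, for every $\tau\ge\tau_0$, every smooth bounded domain $\Omega$ and every $x_0\in\Omega$, some positive data $u_0,v_0\in C^\infty(\overline\Omega)$ generate a classical solution of \eqref{KS} which blows up at a finite time $T$, at the point $x_0$ only. Moreover, there are numbers $\kappa$, $\beta>0$, $a=\frac{1+\kappa}{\chi-1}$ and positive functions $U,V$ with the following properties.
\begin{itemize}
\item[$(i)$] \textbf{Behavior of $\theta(t)=u(x_0,t)/v(x_0,t)^\chi$.} For some $\theta_\infty>0$,
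\[
\theta(t)=\theta_\infty(T-t)^\kappa\big(1+O((T-t)^\beta)\big)\quad\text{as }t\to T.
\]
\item[$(ii)$] \textbf{The intermediate profile.} With $\xi=\frac{|x-x_0|^2}{4(T-t)}$,
\[
\big\|(T-t)^{a+1}u(t)-U(\xi)\big\|_{L^\infty(\Omega)}+\big\|(T-t)^{a}v(t)-V(\xi)\big\|_{L^\infty(\Omega)}\le C(T-t)^\beta .
\]
\item[$(iii)$] \textbf{The final profile.} As $t\to T$, $(u,v)$ converges locally uniformly in $\Omega\setminus\{x_0\}$ to a pair $(u^*,v^*)$, and for some $c_1,c_2>0$,
\[
u^*(x)\sim c_1|x-x_0|^{-2a-2},\qquad v^*(x)\sim c_2|x-x_0|^{-2a}\quad\text{as }x\to x_0.
\]
\item[$(iv)$] \textbf{The anomalous exponent.} We have $\kappa>0$. As $\tau\to\infty$, there is $b=b(\tau)$ such that $\sup_{\xi\ge0}|V(\xi)-(1+b\tau\xi)^{-\alpha}|\to0$ and
\[
\kappa\asymp b\asymp\begin{cases}\tau^{-m/(1+m)}&\text{if }m<1,\\ (\ln\tau/\tau)^{1/2}&\text{if }m=1,\\ \tau^{-1/2}&\text{if }m>1.\end{cases}
\]
\end{itemize}
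\end{theorem}

Our second result needs no condition on $\tau$. Put $\chi_{JL}=\infty$ if $N\le10$, and $\chi_{JL}=1+\frac4{N-4-2\sqrt{N-1}}$ if $N\ge11$.

\begin{theorem}\label{th2}
Let $N\ge3$, $\tau>0$ and $\frac{N+2}{N-2}<\chi<\chi_{JL}$. For every smooth bounded $\Omega$ and every $x_0\in\Omega$, there are smooth positive data for which the solution of \eqref{KS} blows up in finite time, at $x_0$ only, and satisfies $(i)$--$(iii)$ above. Here $\kappa$ is a real number which can be taken arbitrarily close to $0$.
\end{theorem}

\begin{remark}[Novelty]
Theorem \ref{th1} proves the blowup half of the Fujie--Senba conjecture in the regime where their boundedness theorem holds. It needs no symmetry of $\Omega$. Since \eqref{KS} is invariant under $(u,v)\mapsto(cu,cv)$, the mass can be prescribed in both theorems. The speed $\|v(t)\|_{L^\infty}\asymp(T-t)^{-(1+\kappa)/(\chi-1)}$ in Theorem \ref{th1} exceeds the one found in \cite{DKZ} by a power. For $N=3$, we have $\kappa\asymp\tau^{-(\chi-3)/(3\chi-5)}$.
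\end{remark}

\begin{remark}[What is not proved]
For a fixed moderate $\tau$, such as $\tau=1$, we do not decide the range $\frac N{N-2}<\chi\le\frac{N+2}{N-2}$, nor the range $\chi\ge\chi_{JL}$ when $N\ge11$. Our initial data depend on $\tau$, and we do not prove that the blowup is stable.
\end{remark}

\begin{remark}[Related methods]
The proof of Theorem \ref{th2} matches two families of solutions near a singular steady state. For scalar equations, including the parabolic--elliptic Keller--Segel system with linear sensitivity, this strategy is found in \cite{BQ,HMV,CRS,NWZ}. Here the exponent $a$ is an additional unknown and the matching takes place in three dimensions, which calls for the transversality statement of Lemma \ref{trans}. Localizing a self-similar solution by adjusting finitely many parameters is also a known principle \cite{CRS,CZ}. We prove the version needed for \eqref{KS}.
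\end{remark}

\medskip\noindent\textbf{The organization.}

-- Section \ref{formal} derives the profile and the exponent $\kappa$ formally.

-- Section \ref{formul} sets up the rigorous problem.

-- Section \ref{exist} deduces both theorems from three propositions.

-- Sections \ref{flat}, \ref{conc} and \ref{lin} prove these propositions. They are independent of each other, and their auxiliary notation is local.

\section{Formal approach}\label{formal}

Nothing in this section is used in the proofs, except for the integral \eqref{I} and its asymptotics \eqref{Ias}. Put $\e=1/\tau$, measure time in units of $\tau$, and drop the term $-v$. The system becomes
\[
\e\partial_tu=\nabla\cdot\big(v^\chi\nabla(u/v^\chi)\big),\qquad\partial_tv=\Delta v+u .
\]
For small $\e$, the ratio $u/v^\chi$ is close to a function $\theta(t)$ near the singularity. As in \cite{DGKZ}, we absorb $\theta$ in the amplitude:
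\[
v=\Big(\frac{\alpha}{\theta\,(T-t)\,Q}\Big)^\alpha,\quad u=\theta Wv^\chi,\quad \xi=\frac{|x|^2}{4(T-t)},\quad s=-\ln(T-t),\quad\kappa=-\frac{\partial_s\theta}\theta .
\]

\subsection{The profile for a given $\theta$}
With primes denoting $\partial_\xi$, we find
\[
\partial_sQ=\xi Q''+(n-\xi)Q'+(1+\kappa)Q-k\xi Q'^2/Q-W .
\]
The flat profile is $Q\approx1+b\xi$ with $b$ small, and the cell equation gives $W\approx1+\frac{\e k}n\xi$ near the origin. The coefficient of $\xi$ therefore obeys
\begin{equation}\label{bode}
\partial_sb\approx\kappa b-kb^2-\frac{\e k}n .
\end{equation}
For $\e=0$, the choice $\kappa=0$ gives the law $b\sim1/(ks)$ of \cite{BK,MZ}. The choice $\kappa=c/s$ gives the law $b\sim(1+c)/(ks)$ of \cite{DGKZ}.

\subsection{The dynamics of $\theta$ for a given profile}
We test the cell equation against the Gaussian $e^{-\e\xi}$. The result is that $\kappa/k$ is close to the mean of $(1+b\xi)^{-1}$ with respect to $(1+b\xi)^{-k}\xi^{n-1}e^{-\e\xi}d\xi$. In other words, $\kappa\approx kI(\e/b)$, where
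\begin{equation}\label{I}
I(\delta)=\frac{\int_0^\infty\delta(\delta+x)^{-k-1}x^{n-1}e^{-x}\,dx}{\int_0^\infty(\delta+x)^{-k}x^{n-1}e^{-x}\,dx}.
\end{equation}
If $m>0$, the denominator tends to $\Gamma(m)$ as $\delta\to0$. Substituting $x=\delta x'$ in the numerator when $m\le1$, we obtain
\begin{equation}\label{Ias}
I(\delta)\sim\frac{B(n,1-m)}{\Gamma(m)}\,\delta^m\ \ (m<1),\qquad I(\delta)\sim\delta\ln\frac1\delta\ \ (m=1),\qquad I(\delta)\sim\frac\delta{m-1}\ \ (m>1).
\end{equation}
Hence \eqref{bode} has an equilibrium, given by
\[
b+\frac\e{nb}=I\Big(\frac\e b\Big).
\]
The flattening of the profile stops, and we expect an exactly self-similar solution.

\section{Formulation of the problem}\label{formul}

\subsection{Similarity variables}
We return to the time unit of \eqref{KS}, take $x_0=0$, and put the blowup time at $t=0$. The pair
\begin{equation}\label{ss}
u_*=|t|^{-a-1}U(\xi),\qquad v_*=|t|^{-a}V(\xi),\qquad\xi=\frac{|x|^2}{4|t|},\quad t<0,
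\end{equation}
solves the equations of \eqref{KS} without the term $-v$ if and only if
\begin{equation}\label{prof}
\xi^{1-n}\Big(\xi^n\big(U'-\chi UV'/V\big)\Big)'=\xi U'+(a+1)U,\qquad\xi V''+nV'+U=\tau(\xi V'+aV).
\end{equation}

\begin{definition}
A \emph{profile} is a triple $(a,U,V)$ with $a>0$, where $U,V$ are positive on $[0,\infty)$, have bounded derivatives near $0$, solve \eqref{prof} on $(0,\infty)$, and are such that $\xi^{a+1}U$ and $\xi^aV$ have finite positive limits as $\xi\to\infty$.
\end{definition}

Fix a profile and let $\ell=(|x|^2+|t|)^{1/2}$. Then $u_*\asymp\ell^{-2a-2}$ and $v_*\asymp\ell^{-2a}$. The gradients of $u_*$ and $v_*$ are locally bounded, so the equations hold weakly across $x=0$.

Consider a backward parabolic cylinder of radius $\frac12$ whose vertex satisfies $\ell=1$. There $u_*$ and $v_*$ are bounded above and below. Interior estimates \cite{LSU} give a H\"older bound for $\nabla v_*$, and then bounds for all derivatives by bootstrap. By scaling,
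\begin{equation}\label{symb}
|\partial_t^i\nabla^j\ln u_*|+|\partial_t^i\nabla^j\ln v_*|\le C_{ij}\,\ell^{-2i-j}\quad\text{for }(i,j)\ne(0,0).
\end{equation}

\subsection{Localization and linearization}
Choose $r>0$ with $\overline{B_{4r}}\subset\Omega$, and $\phi\in C_c^\infty(B_{4r})$ equal to $1$ on $B_{3r}$. Set
\[
h=\phi\ln u_*,\qquad z=\phi\ln v_*,\qquad\varrho=e^{h-z},\qquad\mathbf b=2\nabla h-\chi\nabla z .
\]
We look for a solution on $\Omega\times[-T,0)$, with $T\le1$, in the form
\begin{equation}\label{ansatz}
u=e^h(1+q),\qquad v=e^{z+p}.
\end{equation}
For $\psi=(q,p)$, define
\[
L\psi=\begin{pmatrix}\partial_tq-\Delta q-\nabla\cdot(\mathbf bq-\chi\nabla p)+(\nabla\cdot\mathbf b)q+\chi\nabla h\cdot\nabla p\\ \tau\partial_tp-\Delta p-2\nabla z\cdot\nabla p-\varrho(q-p)\end{pmatrix}.
\]
Given a \emph{source} $g=(F,f_1,f_2)$, we write $L\psi=g$ when $L\psi=(\nabla\cdot F+f_1,f_2)$ holds weakly, with $\partial_\nu p=0$ and $(\nabla q+F)\cdot\nu=0$ on $\partial\Omega$. A direct computation turns \eqref{KS} into $L\psi=g(\psi)$, where
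\begin{equation}\label{source}
\begin{gathered}
F=-\chi q\nabla p,\qquad f_1=-\chi q\nabla h\cdot\nabla p+E_1(1+q),\\
f_2=|\nabla p|^2+\varrho\big((1+q)e^{-p}-1-q+p\big)+E_2,
\end{gathered}
\end{equation}
and
\[
E_1=e^{-h}\nabla\cdot\big(e^h\nabla(h-\chi z)\big)-\partial_th,\qquad E_2=\Delta z+|\nabla z|^2+\varrho-1-\tau\partial_tz .
\]
On $B_{3r}$ we have $E_1=0$ and $E_2=-1$. So \eqref{symb} gives, on $\Omega\times[-1,0)$,
\begin{equation}\label{coef}
|E_1|+|E_2|\le C,\qquad|\nabla h|+|\nabla z|\le C\ell^{-1},\qquad\varrho+|\nabla\cdot\mathbf b|\le C\ell^{-2}.
\end{equation}
For $0<\beta<\frac12$, we use the following norms, which are invariant under parabolic scaling:
\[
\|\psi\|=\sup\Big(\frac{|q|+|p|}{\min(1,T^{-\beta}\ell^{2\beta})}+T^\beta|t|^{\frac12-\beta}|\nabla p|\Big),\qquad
\|g\|=T^\beta\sup\Big(|t|^{\frac12-\beta}|F|+|t|^{1-\beta}(|f_1|+|f_2|)\Big).
\]

\section{The existence proof without technical details}\label{exist}

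\begin{proposition}[Flat profiles]\label{Pflat}
Let $\chi>\frac N{N-2}$. For all large $\tau$ there is a profile with $a=\alpha(1+\kappa)$ which satisfies item $(iv)$ of Theorem \ref{th1}.
\end{proposition}

\begin{proposition}[Concentrated profiles]\label{Pconc}
Let $\tau>0$ and $\frac{N+2}{N-2}<\chi<\chi_{JL}$. There is a sequence of profiles with $V(0)=1$, $U(0)\to\infty$ and $a\to\alpha$.
\end{proposition}

\begin{proposition}[The linearized problem]\label{Plin}
Fix a profile. There are $\beta\in(0,\min(a,\frac12))$ and $C>0$ such that, for all small $T$, there is a linear map $\mathcal R$ with $L\mathcal Rg=g$ and $\|\mathcal Rg\|\le C\|g\|$. The value of $\mathcal Rg$ at $t=-T$ belongs to $C_c^\infty(\Omega)^2$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
Take the profile from Proposition \ref{Pflat} or \ref{Pconc}. By \eqref{source}, \eqref{coef} and $\ell^2\ge|t|$, we have for $\|\psi\|,\|\tilde\psi\|\le1$
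\[
\|g(0)\|\le CT,\qquad\|g(\psi)-g(\tilde\psi)\|\le C\big(T+\|\psi\|+\|\tilde\psi\|\big)\|\psi-\tilde\psi\| .
\]
For small $T$, the map $\psi\mapsto\mathcal Rg(\psi)$ is thus a contraction on a ball of radius $C'T$.

Its fixed point defines, through \eqref{ansatz}, a weak solution of \eqref{KS} on $[-T,0)$. The initial values are smooth, positive, and constant near $\partial\Omega$. The functions $u,v,1/u,1/v,\nabla v$ are bounded up to each time $t<0$, so the solution is classical \cite{LSU}.

The bound on $\|\psi\|$ shows that $u,v,1/v$ are bounded outside $B_r$, and that
\begin{equation}\label{ratio}
\Big|\frac u{u_*}-1\Big|+\Big|\frac v{v_*}-1\Big|\le C\ell^{2\beta}=C|t|^\beta(1+4\xi)^\beta\quad\text{in }B_{3r}.
\end{equation}
Hence the origin is the only blowup point. Evaluating \eqref{ratio} at $x=0$ gives $(i)$, because $a\chi-a-1=\kappa$. Since $\beta<a$, the functions $(1+\xi)^\beta U$ and $(1+\xi)^\beta V$ are bounded, and $(ii)$ follows. Away from the origin, interior estimates bound $\partial_tu$ and $\partial_tv$ up to $t=0$. So the limits $u^*,v^*$ exist, and \eqref{ratio} gives $(iii)$. Item $(iv)$ is part of Proposition \ref{Pflat}.
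\end{proof}

\section{Construction of the flat profiles}\label{flat}

In this section we prove Proposition \ref{Pflat}. Let $\e=1/\tau$. We look for
\[
a=\alpha(1+\kappa),\qquad V(\xi)=Q(\tau\xi)^{-\alpha},\qquad U(\xi)=\tau\alpha\,(WQ^{-k})(\tau\xi),
\]
and we denote the argument of $Q$ and $W$ again by $\xi$. With $P=Q'$ and $\zeta=\xi P/Q$, system \eqref{prof} becomes
\begin{align}
\xi Q''+(n-\xi)Q'+(1+\kappa)Q-k\xi Q'^2/Q&=W,\label{Qeq}\\
\xi W''+(n-k\zeta-\e\xi)W'&=\e\big(k(1-\zeta)+\alpha\kappa\big)W.\label{Weq}
\end{align}

Our unknowns are the numbers $\kappa,b$ and the functions $j=P'/P$ and $K=W'/(\e W)$. They determine $Q$ and $W$ through
\[
Q(0)=1,\qquad P(0)=b,\qquad W(0)=1+\kappa+nb .
\]
For $j$ bounded, the last condition says that \eqref{Qeq} holds at $\xi=0$. The derivative of \eqref{Qeq} and equation \eqref{Weq} are equivalent to
\begin{align}
\xi j'+(n+1-\xi)j&=F_1-\kappa,& F_1&=\frac{\e KW}P+k\frac PQ(1+2\xi j-\zeta)-\xi j^2,\label{jeq}\\
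\xi K'+(n-k\zeta-\e\xi)K&=F_2+\alpha\kappa,& F_2&=k(1-\zeta)-\e\xi K^2.\label{Keq}
\end{align}
The left-hand sides have the form $\xi(\rho f)'/\rho$, with the weights
\[
\rho_1=\xi^{n+1}e^{-\xi},\qquad\rho_2=\xi^nQ^{-k}e^{-\e\xi}.
\]
Let $\av F_\rho$ denote the mean of $F$ with respect to $\rho\,d\xi/\xi$, and set
\begin{equation}\label{Sop}
\mathcal S_\rho F(\xi)=\frac1{\rho(\xi)}\int_0^\xi\big(F-\av F_\rho\big)\rho\,\frac{dx}x=-\frac1{\rho(\xi)}\int_\xi^\infty\big(F-\av F_\rho\big)\rho\,\frac{dx}x .
\end{equation}
Then $f=\mathcal S_\rho F$ solves $\xi(\rho f)'/\rho=F-\av F_\rho$. Each of the two equations thus proposes its own value of $\kappa$:
\[
\kappa_1=\av{F_1}_{\rho_1},\qquad\kappa_2=-\alpha^{-1}\av{F_2}_{\rho_2}.
\]
We will choose $b$ so that these two values agree.

\subsection{An invariant set}
Let
\[
\sigma=\tfrac18\min(m,1),\quad\eta=\e^{\sigma/2},\quad\lambda=\e^{\sigma/3},\quad\overline K=(1+\e^{2/3}\xi)^{-\sigma}(1+\e\xi)^{\sigma-1}.
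\]

\begin{definition}
For $A\ge1$, let $\mathcal C$ be the set of $(j,K,\kappa,b)\in C((0,\infty))^2\times\R^2$ such that
\[
|j|\le\frac\eta{1+\xi},\qquad|K|\le A\overline K,\qquad|\kappa|\le\eta,\qquad\e^{2/3}\le b\le\e^\sigma .
\]
\end{definition}

Let $\Pi$ be the projection of $\R$ onto $[\e^{2/3},\e^\sigma]$, and define
\[
\mathcal F(j,K,\kappa,b)=\big(\mathcal S_{\rho_1}F_1,\ \mathcal S_{\rho_2}F_2,\ \kappa_1,\ \Pi(b+\kappa_1-\kappa_2)\big).
\]
Below, $\e\le\e_0(A)$. The terms $o(1)$ tend to zero with $\e$, uniformly on $\mathcal C$.

\begin{lemma}\label{inv}
There is $A$ such that, for all small $\e$, the map $\mathcal F$ has a fixed point in $\mathcal C$.
\end{lemma}

\begin{proof}
In this proof, $C$ does not depend on $A$ or $\e$.

\emph{Step 1: Size of $P$, $Q$ and $W$.} The bound on $j$ places $P/b$ and $Q/(1+b\xi)$ between $(1+\xi)^{-\eta}$ and $(1+\xi)^\eta$. With $x=\e\xi$, we have
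\begin{equation}\label{Kbar}
\overline K\le\lambda x^{-\sigma}(1+x)^{\sigma-1},
\end{equation}
hence $|\ln(W/W(0))|\le CA\lambda(1+\ln(1+x))$. Since $\eta\ln\e\to0$, we conclude that
\begin{equation}\label{size}
\Big|\ln\frac Pb\Big|+\Big|\ln\frac Q{1+b\xi}\Big|+|\ln W|\le o(1)\big(1+\ln(1+\e\xi)\big).
\end{equation}
Integrating $|(\xi P)'-P|\le\eta P$ gives $|\xi P-(Q-1)|\le\eta(Q-1)$. Therefore
\begin{equation}\label{zeta}
0\le\zeta\le1+\eta,\qquad|1-\zeta|\le Q^{-1}+\eta .
\end{equation}

\emph{Step 2: The components $j$ and $\kappa$.} Let $J=\sup(1+\xi)|j|$, so that $J\le\eta$. By \eqref{size}, $|\e KW/P|\le CA\e/b$. We also have $P/Q\le Cb$. This follows from \eqref{size} if $\xi\le1/\e$, and from $P/Q=\zeta/\xi$ otherwise. Thus
\[
|F_1|\le C(A\e/b+b+J^2).
\]
Using the first formula in \eqref{Sop} for $\xi\le1$ and the second for $\xi\ge1$, we get
\begin{equation}\label{jest}
\sup(1+\xi)|\mathcal S_{\rho_1}F_1|+|\kappa_1|\le C(A\e/b+b+J^2).
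\end{equation}
The right-hand side is at most $C(A\e^{1/3}+2\e^\sigma)$, which is less than $\eta$ for small $\e$.

\emph{Step 3: The component $K$.} Let $\Phi=(1+\e^{2/3}\min(\xi,1/\e))^{-\sigma}$. Note that $\Phi\ge\lambda/2$ everywhere, and $\Phi\le\lambda$ for $\xi\ge1/\e$. By \eqref{Kbar}, $\e\xi K^2\le A^2\lambda^2\le\lambda$. By \eqref{size} and the monotonicity of $Q$, we have $Q^{-1}\le C\Phi$. Hence \eqref{zeta} gives $|F_2|\le C\Phi$.

The logarithmic derivative $\xi\partial_\xi\ln(\xi^nQ^{-k})=n-k\zeta$ lies in $[m/2,n]$, while $\xi\partial_\xi\ln\Phi\ge-\sigma\ge-m/8$. Consequently,
\[
\frac1{\rho_2(\xi)}\int_0^\xi\Phi\rho_2\frac{dx}x\le C\Phi(\xi)\quad(\xi\le1/\e),\qquad
\frac1{\rho_2(\xi)}\int_\xi^\infty\Phi\rho_2\frac{dx}x\le\frac{C\lambda}{\e\xi}\quad(\xi\ge1/\e).
\]
Moreover $\rho_2(1/\e)\le C\int_0^\infty\rho_2\,dx/x$. It follows first that
\begin{equation}\label{F2mean}
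|\av{F_2}_{\rho_2}|\le C\lambda\le C\Phi,
\end{equation}
and then, by \eqref{Sop}, that $|\mathcal S_{\rho_2}F_2|\le C_1\overline K$. We fix $A=\max(C_1,1)$.

\emph{Step 4: Conclusion.} We have shown that $\mathcal F(\mathcal C)\subset\mathcal C$. The set $\mathcal C$ is convex, and closed for locally uniform convergence on $(0,\infty)$. The map $\mathcal F$ is continuous by dominated convergence. Its image is relatively compact, since the derivatives of $\mathcal S_{\rho_i}F_i$ are locally bounded, uniformly on $\mathcal C$. The Schauder--Tychonoff theorem applies.
\end{proof}

\subsection{Reduction to a scalar equation}
At a fixed point, $\kappa=\kappa_1$ and \eqref{Qeq} holds, while \eqref{Weq} holds with $\kappa_2$ in place of $\kappa$. Put $\delta=\e/b$, so that $\delta\le\e^{1/3}$.

\begin{lemma}\label{red}
At a fixed point of $\mathcal F$,
\[
\kappa=(1+o(1))\,k\Big(b+\frac\delta n\Big),\qquad\alpha(\kappa_2-\kappa)=\kappa-(1+o(1))\,kI(\delta).
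\]
\end{lemma}

\begin{proof}
By \eqref{jest} and $J\le\eta$, we have $J\le C(\delta+b)$. Hence $\xi j^2\le J^2=o(\delta+b)$.

On bounded intervals of $\xi$, the functions $P/b$, $Q$, $W$ and $\rho_2/\xi^n$ tend to $1$, while $\zeta\to0$ and $F_2\to k$. By \eqref{Sop} and \eqref{F2mean}, $K\to k/n$ there. The first two terms of $F_1$ are $O(\delta)$ and $O(b)$ on the whole half-line. The first claim follows by dominated convergence.

Next, divide \eqref{Qeq} by $Q$. This gives
\begin{equation}\label{Edef}
E:=1+\kappa-\zeta=\frac{W-P(n+\xi j-k\zeta)}Q .
\end{equation}
The equation for $W$ reads
\[
(\rho_2W')'=\e\big(k(1-\zeta)+\alpha\kappa_2\big)W\rho_2/\xi .
\]
Integrating it over $(0,\infty)$, we find $\alpha\kappa_2=k\av{\zeta-1}_{W\rho_2}=k\kappa-k\av E_{W\rho_2}$. As $k-\alpha=1$,
\[
\alpha(\kappa_2-\kappa)=\kappa-k\av E_{W\rho_2}.
\]

It remains to compute the mean of $E$. In the variable $x=\e\xi$, we have $1+b\xi=(\delta+x)/\delta$. By \eqref{size} and \eqref{Edef}, the two functions
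\[
WQ^{-k}(1+b\xi)^k\qquad\text{and}\qquad EWQ^{-k}(1+b\xi)^{k+1}
\]
differ from $1$ by at most $o(1)(1+x)$. Each integrand in \eqref{I} is $x^{n-1}e^{-x}$ times a decreasing function, so the mean of $x$ with respect to it is at most $n$. Hence $\av E_{W\rho_2}=(1+o(1))I(\delta)$.
\end{proof}

\subsection{Conclusion of Proposition \ref{Pflat}}
We first show that $b$ is not an endpoint of its interval.

Suppose that $b=\e^{2/3}$. Then $b=\delta^2=o(\delta)$. By \eqref{Ias} and $m-1<n$, we have $\liminf_{\delta\to0}I(\delta)/\delta>1/n$. Lemma \ref{red} gives $\kappa_2<\kappa_1$, so $\Pi(b+\kappa_1-\kappa_2)>b$. This is impossible at a fixed point.

Suppose that $b=\e^\sigma$. By \eqref{Ias}, $I(\delta)\le\delta^{4\sigma}=\e^{4\sigma(1-\sigma)}=o(b)$. Lemma \ref{red} gives $\kappa_2>\kappa_1$, which is impossible for the same reason.

Thus $b$ is interior, and therefore $\kappa_2=\kappa_1=\kappa$. Both \eqref{Qeq} and \eqref{Weq} hold, and
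\[
\frac\kappa k\sim b+\frac\delta n\sim I(\delta).
\]
In particular $\kappa>0$. By \eqref{Ias}, we have $b\asymp I(\e/b)\asymp\kappa$ in each of the three cases. Solving for $b$ gives the orders in $(iv)$. The convergence $\sup|Q^{-\alpha}-(1+b\xi)^{-\alpha}|\to0$ follows from \eqref{size} for $\xi\le1/\e$. For $\xi\ge1/\e$, both terms are $O(\delta^\alpha)$.

Finally, fix $\e$ and let $\xi\to\infty$. By \eqref{size} and \eqref{Edef}, $E=O(\xi^{-1/2})$. Since $\xi Q'/Q=1+\kappa-E$, the function $\xi^{-1-\kappa}Q$ has a finite positive limit. We also have
\[
F_2+\alpha\kappa=-\kappa+kE-\e\xi K^2=-\kappa+O(\xi^{-1/2}).
\]
The second formula in \eqref{Sop} then gives $\xi W'/W=\e\xi K=\kappa+O(\xi^{-1/2})$, so $\xi^{-\kappa}W$ has a finite positive limit. Since $k(1+\kappa)-\kappa=a+1$, the triple $(a,U,V)$ is a profile.\qed

\section{Construction of the concentrated profiles}\label{conc}

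In this section we prove Proposition \ref{Pconc}. The assumption on $\chi$ is equivalent to
\[
m>\alpha>0,\qquad(m-\alpha)^2<4m .
\]
Let $M=\int_0^\xi Ux^{n-1}dx$ and $\mu=n-1-a$. For solutions regular at the origin, the first equation of \eqref{prof} integrates to
\[
\xi^n(U'-\chi UV'/V)=\xi^nU-\mu M .
\]
We introduce
\[
S=\frac{\xi^{1-n}M}V,\qquad Z=-\frac{\xi V'}V,\qquad H=\frac{\xi^nU}M,
\]
and denote by a dot the derivative in $s=\ln\xi$. Then \eqref{prof} becomes
\begin{equation}\label{SZH}
\begin{aligned}
\dot S&=S(1-n+Z+H),\\
\dot Z&=Z^2-(n-1)Z+HS+\tau\xi(Z-a),\\
\dot H&=H(n-\chi Z-H)+\xi(H-\mu).
\end{aligned}
\end{equation}
For $a=\alpha$, the point $(\alpha,\alpha,m)$ is an equilibrium. It represents the singular steady state. With $X=(\ln(S/\alpha),Z-\alpha,H-m)$ and $d_0=a-\alpha$, we have
\begin{equation}\label{Xeq}
\dot X=AX+\mathcal N(X)+\xi D(X-d_0e_0),
\end{equation}
where $\mathcal N$ is smooth, $\mathcal N(X)=O(|X|^2)$, $\mathcal N_1=0$, and
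\[
A=\begin{pmatrix}0&1&1\\ \alpha m&\alpha-m&\alpha\\0&-\chi m&-m\end{pmatrix},\quad
D=\begin{pmatrix}0&0&0\\0&\tau&0\\0&0&1\end{pmatrix},\quad
e_0=\begin{pmatrix}0\\1\\-1\end{pmatrix},\quad e_1=\begin{pmatrix}1\\0\\0\end{pmatrix}.
\]
The characteristic polynomial of $A$ is $(x+m)(x^2+(m-\alpha)x+m)$. Its roots are $-m$ and $-\gamma\pm i\omega$, with $0<\gamma=\frac{m-\alpha}2<m$ and $\omega>0$. Let $w_0$ and $w$ be eigenvectors for $-m$ and $-\gamma+i\omega$.

The linearized equation
\begin{equation}\label{Xlin}
\dot X=(A+\xi D)X-d_0\,\xi De_0
\end{equation}
has a regular singular point at $\xi=0$. The Frobenius method gives a solution $R=O(\xi)$ for $d_0=1$, and a complex solution $\Psi=\xi^{-\gamma+i\omega}(w+O(\xi))$ for $d_0=0$.

\subsection{The outer solutions}
\begin{lemma}\label{out}
There is $\xi_0$ such that, for small $d=(d_0,d_1)$, equation \eqref{Xeq} has a solution on $[\xi_0,\infty)$ with
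\[
X^{\rm out}_d=d_0e_0+d_1e_1+O(|d|/\xi).
\]
It depends smoothly on $d$, and $X_d^{\rm out}(\xi_0)=Y_d(\xi_0)+O(|d|^2)$. Here $Y_d$ is the unique solution of \eqref{Xlin} of the form $d_0e_0+d_1e_1+O(1/\xi)$.
\end{lemma}

\begin{proof}
Write $X=d_0e_0+d_1e_1+y$ and $G(X)=AX+\mathcal N(X)$. For $y=O(1/\xi)$, equation \eqref{Xeq} is equivalent to
\[
y_1=-\int_\xi^\infty(y_2+y_3)\frac{dx}x,\qquad y_i=-\int_\xi^\infty e^{-D_{ii}(x-\xi)}G_i(X)\frac{dx}x\quad(i=2,3).
\]
Substitute the first formula into the other two, and use the norm $\sup_{\xi\ge\xi_0}\xi(|y_2|+|y_3|)$. On the unit ball, the resulting map is smooth in $(y_2,y_3,d)$ and has Lipschitz constant $O(1/\xi_0)$ in $(y_2,y_3)$. Its value at $y=0$ is $O(|d|)$. The contraction principle with parameters gives the claim for large $\xi_0$. The same argument with $\mathcal N=0$ gives the existence and uniqueness of $Y_d$.
\end{proof}

Along $X^{\rm out}_d$, we have $Z=a+O(1/\xi)$ and $\xi U/V=HS\to\mu\alpha e^{d_1}>0$. This is the behavior at infinity required of a profile.

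\subsection{The inner solutions}
Let $X^{\rm in}$ correspond to the solution of \eqref{prof} which is regular at $\xi=0$, with $V(0)=1$ and $U(0)=\Lambda$. It is obtained from a Volterra system, and it depends continuously on $(\Lambda,a)$.

\begin{lemma}\label{in}
There is $c\in\mathbb C\setminus\{0\}$ with the following property. If $d_0=\Lambda^{-\gamma}\hat d_0$ and $\Lambda$ is large, then $U$ and $V$ exist and are positive on $[0,\xi_0]$. As $\Lambda\to\infty$, uniformly for bounded $\hat d_0$,
\[
\Lambda^\gamma X^{\rm in}(\xi_0)=\re\big(c\Lambda^{i\omega}\Psi(\xi_0)\big)+\hat d_0R(\xi_0)+o(1).
\]
\end{lemma}

\begin{proof}
The pair $(\Lambda^{-1}U,V)(\xi/\Lambda)$ solves \eqref{prof} with both right-hand sides divided by $\Lambda$. It converges locally uniformly, with first derivatives, to $(V_0^\chi,V_0)$, where
\[
\xi V_0''+nV_0'+V_0^\chi=0,\qquad V_0(0)=1.
\]
Let $X^0(s)$ be the corresponding solution of $\dot X=AX+\mathcal N(X)$.

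Since $\chi>\frac{N+2}{N-2}$, the function $V_0$ is positive and its Emden--Fowler orbit converges to that of the singular solution (see \cite{JL} and \cite[Section 9]{QS}). This means that $(Z,HS)\to(\alpha,\alpha m)$. L'H\^opital's rule gives $H\to m$, so $X^0(s)\to0$ as $s\to\infty$. As $|e^{sA}|\le Ce^{-\gamma s}$ for $s\ge0$, it follows that
\[
X^0(s)=\re\big(ce^{(-\gamma+i\omega)s}w\big)+o(e^{-\gamma s})
\]
for some $c\in\mathbb C$. Along $X^0$, the pair $(Z,HS)$ solves the closed planar system
\[
\dot Z=Z^2-(n-1)Z+HS,\qquad (HS)^{\textstyle\cdot}=HS\,(1-(\chi-1)Z),
\]
which has a focus at $(\alpha,\alpha m)$ with eigenvalues $-\gamma\pm i\omega$. A nonconstant orbit approaches this focus at the exact rate $e^{-\gamma s}$. Hence $c\ne0$.

Now fix a large $s_1$. Put $s_*=s_1-\ln\Lambda$ and $s_0=\ln\xi_0$. As $\Lambda\to\infty$, we have $X^{\rm in}(s_*)\to X^0(s_1)$. Let $y(s)=\Lambda^\gamma e^{\gamma s}|X^{\rm in}(s)|$. For large $\Lambda$, $y(s_*)\le C$ with $C$ independent of $s_1$. While $|X^{\rm in}|\le1$, Duhamel's formula gives
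\[
y(s)\le C+C\int_{s_*}^s\Big(\Lambda^{-\gamma}e^{-\gamma s'}y^2+e^{s'}y+|\hat d_0|e^{(1+\gamma)s'}\Big)ds'.
\]
We have $\int_{s_*}^\infty\Lambda^{-\gamma}e^{-\gamma s'}ds'=e^{-\gamma s_1}/\gamma$. So, for large $s_1$, Gronwall's lemma and a continuity argument give $y\le C$ on $[s_*,s_0]$. In particular $X^{\rm in}$ stays small there, and $U,V$ stay positive.

The function $X^{\rm lin}=\Lambda^{-\gamma}\big(\re(c\Lambda^{i\omega}\Psi)+\hat d_0R\big)$ solves \eqref{Xlin}. Applying Gronwall's lemma to $X^{\rm in}-X^{\rm lin}$, we obtain
\[
\limsup_{\Lambda\to\infty}\Lambda^\gamma\big|(X^{\rm in}-X^{\rm lin})(s_0)\big|\le Ce^{\gamma s_1}\big|X^0(s_1)-\re(ce^{(-\gamma+i\omega)s_1}w)\big|+Ce^{-\gamma s_1}.
\]
The right-hand side tends to zero as $s_1\to\infty$.
\end{proof}

\subsection{Transversality}
The real solutions of $\dot X=(A+\xi D)X$ form a three-dimensional space. It contains
\[
\mathcal O=\operatorname{span}(\re\Psi,\im\Psi),\qquad\mathcal P=\{Y_d-d_0R:\ d\in\R^2\}.
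\]

\begin{lemma}\label{trans}
The map $d\mapsto Y_d-d_0R$ is injective, and the planes $\mathcal O$ and $\mathcal P$ are distinct.
\end{lemma}

\begin{proof}
We use the Laplace transform and the classical Euler transform of Fuchsian systems.

\emph{Step 1: An auxiliary system.} For $\nu>0$, consider
\begin{equation}\label{oku}
(x+D)f'=-(A+\nu)f,\qquad x>0 .
\end{equation}
The point $x=0$ is regular singular. The coefficients of a power series solution $\sum f^lx^l$ satisfy $(l+1)Df^{l+1}=-(A+\nu+l)f^l$. The first row of this relation says that $(\nu+l)f^l_1=-f^l_2-f^l_3$. So there is exactly one such solution for each value of $Df(0)$ in the range of $D$.

The Wronskian behaves like $x^{-\nu}$ at $0$, so not all solutions are bounded there. Hence the space $\mathcal H_\nu$ of real solutions bounded near $0$ consists of these power series. The map $f\mapsto Df(0)$ is an isomorphism from $\mathcal H_\nu$ onto the range of $D$.

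At infinity, $xf'=-(A+\nu+O(1/x))f$. Every nonzero real solution therefore has one of the two forms
\begin{equation}\label{alt}
f=x^{m-\nu}\big(c_0w_0+o(1)\big),\ c_0\neq0,\qquad\text{or}\qquad f=x^{\gamma-\nu}\big(\re(c_+x^{-i\omega}w)+o(1)\big),\ c_+\ne0.
\end{equation}

\emph{Step 2: Injectivity.} We have $Ae_0=(0,-m,-(\chi-1)m)^T$ and $Ae_1=(0,\alpha m,0)^T$, and these vectors form a basis of the range of $D$. So the condition $Df(0)=-A(d_0e_0+d_1e_1)$ defines an isomorphism $d\mapsto f$ from $\R^2$ onto $\mathcal H_1$. Integration by parts shows that
\[
d_0e_0+d_1e_1+\int_0^\infty e^{-\xi x}f(x)\,dx
\]
solves \eqref{Xlin}. By the uniqueness in Lemma \ref{out}, it equals $Y_d$.

For $d\ne0$, the two cases of \eqref{alt} give, as $\xi\to0$,
\[
Y_d=\xi^{-m}\big(c_0\Gamma(m)w_0+o(1)\big)\qquad\text{or}\qquad Y_d=\xi^{-\gamma}\big(\re(c_+\Gamma(\gamma-i\omega)\xi^{i\omega}w)+o(1)\big).
\]
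In both cases $Y_d$ is unbounded, so $Y_d\ne d_0R$.

\emph{Step 3: The planes are distinct.} Suppose that $\mathcal P=\mathcal O$. Then $Y_d=O(\xi^{-\gamma})$ for all $d$, so every nonzero $f\in\mathcal H_1$ has the second form in \eqref{alt}.

Fix an integer $l>m$. The derivative $f^{(l)}$ solves \eqref{oku} with $\nu=1+l$, and
\[
f^{(l)}=(-x)^{-l}\big[(A+l)\cdots(A+1)+O(1/x)\big]f .
\]
Since $\omega\ne0$, it has the second form in \eqref{alt} too. Define
\[
g(x)=\int_0^\infty y^{l-m-1}f^{(l)}(x+y)\,dy .
\]
The integral converges and is bounded near $x=0$. Writing $x+D=(x+y+D)-y$ and integrating by parts, we get
\[
(x+D)g'=-(A+1+l)g+(l-m)g=-(A+1+m)g .
\]
Thus $g\in\mathcal H_{1+m}$. The substitution $y=xy'$ shows that $g$ has the second form in \eqref{alt} with $\nu=1+m$. Indeed, the coefficient $c_+$ of $f^{(l)}$ is multiplied by $B(l-m,m+1-\gamma+i\omega)\ne0$. So $f\mapsto g$ is injective, and therefore onto $\mathcal H_{1+m}$. Consequently, every $g\in\mathcal H_{1+m}$ is $O(x^{\gamma-m-1})$ at infinity.

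Let $\mathbf l\ne0$ be a row vector with $\mathbf lA=-m\mathbf l$. For $g\in\mathcal H_{1+m}$,
\[
\big(\mathbf l(x+D)g\big)'=-\mathbf l(A+m)g=0,\qquad\mathbf l(x+D)g=O(x^{\gamma-m})\to0\quad\text{as }x\to\infty .
\]
Hence $\mathbf lDg(0)=0$ for all such $g$, and Step 1 yields $\mathbf lD=0$. Then $\mathbf l$ is a multiple of $(1,0,0)$, which is not a left eigenvector of $A$. This is a contradiction.
\end{proof}

\subsection{Conclusion of Proposition \ref{Pconc}}
We solve $X^{\rm in}(\xi_0)=X^{\rm out}_d(\xi_0)$ for the three unknowns $\vartheta=\omega\ln\Lambda$ and $\hat d=\Lambda^\gamma d\in\R^2$. By Lemmas \ref{out} and \ref{in}, this equation reads
\[
\re\big(ce^{i\vartheta}\Psi(\xi_0)\big)-\big(Y_{\hat d}-\hat d_0R\big)(\xi_0)=o(1)\quad\text{as }\vartheta\to\infty,
\]
with an error which is continuous, and uniformly small for bounded $\hat d$.

The curve $\vartheta\mapsto\re(ce^{i\vartheta}\Psi)$ is an ellipse in $\mathcal O$ centered at $0$. By Lemma \ref{trans}, it crosses $\mathcal P$ transversally. So the left-hand side, which is $2\pi$-periodic in $\vartheta$, has a nondegenerate zero $(\vartheta^*,\hat d^*)$. By the Brouwer degree, the full equation has a solution near $(\vartheta^*+2\pi l,\hat d^*)$ for every large integer $l$. Each such solution is a profile, with $a=\alpha+O(\Lambda^{-\gamma})$.\qed

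\section{The linearized problem: a finite dimensional reduction}\label{lin}

In this section we prove Proposition \ref{Plin}. We solve one problem in $\R^N$ and one in $\Omega$, and then we glue the two solutions.

\subsection{The singular region}
Let $L_*$ be the operator $L$ on $\R^N$, with $h=\ln u_*$ and $z=\ln v_*$. It is invariant under parabolic scaling.

\begin{lemma}\label{whole}
There are $\beta\in(0,\min(a,\frac12))$, $C>0$ and a finite dimensional space $\mathcal Y\subset C_c^\infty(\R^N)^2$ with the following property. To each source $g$ on $\R^N\times[-T,0)$ with bounded support, one can linearly associate a solution of $L_*\psi=g$ such that $\psi(\sqrt T\,\cdot,-T)\in\mathcal Y$ and $\|\psi\|\le C\|g\|$.
\end{lemma}

\begin{proof}
By scaling we may take $T=1$. Write $\av x=(1+|x|^2)^{1/2}$. Let $\mathcal X$ be the completion of $C_c^\infty(\R^N)^2$ for the norm
\[
|\psi|_{\mathcal X}=\sup\frac{|q|}{\av x}+|p(0)|+\sup|\nabla p| .
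\]
It consists of the pairs with $q\in C$, $p\in C^1$, and $q=o(|x|)$, $\nabla p=o(1)$ at infinity.

\emph{Step 1: One time step.} For $-1\le t\le-\frac14$, \eqref{symb} gives
\begin{equation}\label{lower}
\begin{gathered}
|\mathbf bq-\chi\nabla p|+|(\nabla\cdot\mathbf b)q|+|\nabla h\cdot\nabla p|\le C|\psi|_{\mathcal X},\\
|\nabla z\cdot\nabla p|+\varrho|q-p|\le C\av x^{-1}|\psi|_{\mathcal X}.
\end{gathered}
\end{equation}
The operators $\nabla e^{t\Delta}$ and $e^{t\Delta}\nabla\cdot$ have norm $O(t^{-1/2})$ on $L^\infty$. So Duhamel's formula for the heat equations $\partial_t-\Delta$ and $\tau\partial_t-\Delta$ solves the Cauchy problem for $L_*\psi=g$ on this interval. The $\mathcal X$ norm of the solution is bounded by $C(|\psi(-1)|_{\mathcal X}+\sup|g|)$.

For $g=0$, define the operator $\mathcal T:\psi(\cdot,-1)\mapsto\psi(\cdot/2,-\frac14)$ on $\mathcal X$. We claim that its essential spectral radius is at most $\frac12$.

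By \eqref{lower}, the Duhamel integrals have a $q$ component bounded in $C^{1/2}(\R^N)$. Their $p$ component is bounded in $C^{1,1/2}(\R^N)$, with gradient $O(\av x^{-1})$. They therefore define a compact operator on $\mathcal X$.

Consider now the free heat flow followed by the dilation. It multiplies $\sup|\nabla p|$ by at most $\frac12$, and the value $p(0)$ contributes an operator of rank one. Its $q$ component satisfies
\[
|(e^{3\Delta/4}q)(x/2)|\le\Big(\frac{|x|}2+C\Big)\sup\frac{|q|}{\av x},
\]
and it is compact after multiplication by a cutoff to a ball of radius $R$. So, for every $R$, the operator $\mathcal T$ is the sum of a compact operator and an operator of norm at most $\frac12+C/R$. This proves the claim.

\emph{Step 2: Choice of the initial data.} Outside the closed disk of radius $\frac12$, the spectrum of $\mathcal T$ consists of isolated eigenvalues of finite multiplicity. We choose $\beta\in(0,\min(a,\frac12))$ so that it avoids the circle of radius $4^{-\beta}$. Let $P_u$ be the spectral projection associated with the exterior of this circle. It has finite rank, and for some $r_1<4^{-\beta}<r_2$,
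\[
|\mathcal T^l(1-P_u)|\le Cr_1^l,\qquad|\mathcal T^{-l}P_u|\le Cr_2^{-l}\qquad(l\ge0),
\]
where the inverse is taken on the range of $P_u$. By density, there is $\mathcal Y\subset C_c^\infty(\R^N)^2$ which $P_u$ maps isomorphically onto its range.

For a solution of $L_*\psi=g$, put $\psi_l=\psi(2^{-l}\cdot,-4^{-l})$. By scale invariance,
\[
\psi_{l+1}=\mathcal T\psi_l+g_l,\qquad|g_l|_{\mathcal X}\le C4^{-\beta l}\|g\|,
\]
where $g_l\in\mathcal X$ depends linearly on $g$ alone. We choose $\psi_0\in\mathcal Y$ by the condition
\[
P_u\psi_0=-\sum_{l\ge0}\mathcal T^{-l-1}P_ug_l .
\]
Then $P_u\psi_l=-\sum_{i\ge l}\mathcal T^{l-i-1}P_ug_i$. Summing geometric series for both projections, we get $|\psi_l|_{\mathcal X}\le C4^{-\beta l}\|g\|$. With Step 1, this gives for all $t\in[-1,0)$
\begin{equation}\label{rough}
|q|+|p|\le C|t|^{\beta-\frac12}\ell\,\|g\|,\qquad|\nabla p|\le C|t|^{\beta-\frac12}\|g\| .
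\end{equation}

\emph{Step 3: Improvement for large $|x|/\sqrt{|t|}$.} By \eqref{symb} and \eqref{rough}, the terms listed in \eqref{lower} form a source of norm at most $C\|g\|$ on the whole interval $[-1,0)$. For $-1\le t_1\le t<0$, we have
\[
\int_{t_1}^t\Big((t-t')^{-\frac12}|t'|^{\beta-\frac12}+|t'|^{\beta-1}\Big)dt'\le C|t_1|^\beta .
\]
Duhamel's formula therefore gives
\[
|q(x,t)|+|p(x,t)|\le\big|e^{(t-t_1)\Delta}q(t_1)\big|(x)+\big|e^{(t-t_1)\Delta/\tau}p(t_1)\big|(x)+C|t_1|^\beta\|g\| .
\]
The choice $t_1=-1$ yields $|q|+|p|\le C\|g\|$, since $\psi_0\in\mathcal Y$. If $\ell(x,t)\le1$, the choice $t_1=-\ell^2$ and \eqref{rough} yield $|q|+|p|\le C\ell^{2\beta}\|g\|$. Hence $\|\psi\|\le C\|g\|$.
\end{proof}

\subsection{The regular region}
Let $L_0\psi=(\partial_tq-\Delta q+\chi\Delta p,\ \tau\partial_tp-\Delta p)$. The Neumann heat kernel $G$ of $\Omega$ is symmetric and satisfies
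\[
|\nabla_xG(x,x',t)|\le Ct^{-\frac{N+1}2}e^{-c|x-x'|^2/t}
\]
on bounded time intervals \cite{Mora}. So $\nabla e^{t\Delta}$ and $e^{t\Delta}\nabla\cdot$ again have norm $O(t^{-1/2})$ on $L^\infty(\Omega)$.

We solve $L_0\psi=g$ in $\Omega$ with $\psi(-T)=0$, first for $p$ and then for $q$. Since $\beta<\frac12$, we have $\int_{-\infty}^t(t-t')^{-1/2}|t'|^{\beta-1}dt'=C|t|^{\beta-1/2}$. Together with the integral in Step 3 above, this gives
\begin{equation}\label{outer}
|q|+|p|+T^\beta|t|^{\frac12-\beta}|\nabla p|\le C\|g\| .
\end{equation}

\subsection{Conclusion of Proposition \ref{Plin}}
Take $\phi_1\in C_c^\infty(B_{2r})$ equal to $1$ on $B_r$, and put $\phi_2=1-\phi_1$. Take smooth functions $\tilde\phi_i$ equal to $1$ near the support of $\phi_i$, with $\tilde\phi_1$ supported in $B_{3r}$ and $\tilde\phi_2=0$ on $B_{r/2}$.

Let $\psi^1$ solve $L_*\psi^1=\phi_1g$ as in Lemma \ref{whole}, and let $\psi^2$ solve $L_0\psi^2=\phi_2g$ as above. Define
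\[
\mathcal R_0g=\tilde\phi_1\psi^1+\tilde\phi_2\psi^2 .
\]
For $T\le r^2/4$, we have $\ell^2\ge T$ on the support of $\tilde\phi_2$. So Lemma \ref{whole} and \eqref{outer} give $\|\mathcal R_0g\|\le C\|g\|$.

Since $L=L_*$ on $B_{3r}$, we have $L\mathcal R_0g=g+\mathcal Eg$. The source $\mathcal Eg=(F',f_1',f_2')$ collects the commutators with $\tilde\phi_i$ and the terms of $(L-L_0)(\tilde\phi_2\psi^2)$. All of these are supported in $|x|\ge r/2$, where the coefficients are bounded. We write the commutators acting on $q$ in the form
\[
\Delta(\tilde\phi q)-\tilde\phi\Delta q=2\nabla\cdot(q\nabla\tilde\phi)-q\Delta\tilde\phi,
\]
so that no derivative of $q$ appears in $F'$ or $f'_i$. Then $F'$ vanishes near $\partial\Omega$, and
\[
|F'|\le C\|g\|,\qquad|f_1'|+|f_2'|\le C\big(1+T^{-\beta}|t|^{\beta-\frac12}\big)\|g\| .
\]
Therefore $\|\mathcal Eg\|\le C\sqrt T\|g\|$.

For small $T$, the operator $\mathcal R=\mathcal R_0(1+\mathcal E)^{-1}$ is thus a right inverse of $L$, bounded uniformly in $T$. The initial value of $\mathcal Rg$ has the form $\tilde\phi_1Y(\cdot/\sqrt T)$ with $Y\in\mathcal Y$, so it belongs to $C_c^\infty(\Omega)^2$.\qed

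\end{document}
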